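# Completeness of Coupling for Spin Systems from Optimal Transport Duality

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a spin system on a graph of bounded degree is coupling independent if and only if it is spectrally independent in the $\ell_\infty$ sense. The central estimate is a bound on the potentials of the dual transport problem. When marginals are bounded below, it follows that $\ell_\infty$ spectral independence is equivalent to the absence of complex zeros near the given parameters, and that it implies strong spatial mixing. We also obtain deterministic counting algorithms, and show that neither the degree bound nor the $\ell_\infty$ norm can be dropped.

## I. Introduction

Spin systems are probability distributions defined by local constraints on a graph. Colourings, independent sets and the Ising model are standard examples. Much of their algorithmic theory concerns how far the distribution moves when the spin of one vertex is fixed. *Spectral independence* [2], [3], [4] measures this one vertex at a time. In its $\ell_\infty$ form, it says that the changes in the single-vertex marginals have a bounded sum. *Coupling independence* [5], [6] measures it jointly. It says that the two distributions can be coupled so that the expected number of disagreements is bounded.

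Coupling independence implies spectral independence. So does a contractive coupling of the Glauber dynamics [7], [8], and so does the absence of complex zeros of the partition function [9], [10]. The problem studied here is whether one can go back. Liu [8] asked whether spectral independence implies correlation decay, such as strong spatial mixing, or the absence of zeros. The converse for coupling independence is also of algorithmic interest, since coupling independence gives deterministic approximate counting [6].

The obstacle is that a coupling must control all vertices together, whereas the hypothesis concerns each vertex separately. If one couples the vertices in turn, each disagreement can create many new ones. On lattices one can exploit the small boundaries of boxes, but general graphs have no such sets.

We take our approach from Barthe, Gao, Wang and Zhou [1]. To prove completeness of a coupling-based logic for quantum programs, they use transport duality to replace the existence of a coupling by inequalities for *split* assertions, which are sums of unary assertions. For spin systems, duality replaces coupling independence by an inequality for every Lipschitz potential. Spectral independence is the same inequality for the potentials that split further, as sums over vertices. We prove that these potentials suffice.

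### Contributions

The main result is a completeness theorem. On a graph of maximum degree $\Delta$, spectral independence in $\ell_\infty$ with constant $\eta\ge1$ implies coupling independence with constant
$$(8\Delta)^{12\eta}.$$
Arbitrary hard constraints are allowed. The bound does not depend on the number of vertices, the number of spins, or the size of the marginals.

The proof has two parts. The first is a recursion for dual potentials. It shows that coupling the spins of any $N$ prescribed vertices costs $O_{\Delta,\eta}(\log\log N)$. The second shows that the best coupling constant $C$ is determined, up to a factor of two, by a ball of radius about $2C$. Together they give $C\le O_{\Delta,\eta}(\log C)$, which bounds $C$.

We then answer both parts of Liu's question. The answer is positive for the $\ell_\infty$ form of spectral independence, and negative for the weaker form that bounds only the largest eigenvalue of the influence matrix.

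### Summary of contributions

- Spectral independence in $\ell_\infty$ is equivalent to coupling independence on graphs of bounded degree (Theorems V.1 and V.3).
- With bounded marginals, both are equivalent to zero-freeness and imply strong spatial mixing (Theorem VI.4). They also give a deterministic approximation scheme (Theorem VI.5).
- Completeness fails for the eigenvalue form (Proposition VII.1), and it fails without a degree bound (Proposition VII.2).

## II. Notation and Preliminaries

*a) Spin systems.* Let $G=(V,E)$ be a finite graph of maximum degree at most $\Delta$, where $\Delta\ge2$. Let $Q$ be a set of $q$ spins. A *spin system* is a distribution on $Q^V$ of the form
$$\mu(\sigma)=\frac1Z\prod_K\varphi_K(\sigma_K).$$
Here $K$ ranges over the nonempty cliques of $G$, and the factors $\varphi_K$ are nonnegative. We write $\mu(f)$ for the expectation of $f$, and $\mu_B$ for the marginal on $B\subseteq V$. The ball and the sphere of radius $r$ about $u$ in $G$ are $B_r(u)$ and $S_r(u)$. They have at most $\Delta^{r+1}$ and $\Delta^r$ vertices, respectively.

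*b) Pinnings.* A *pinning* $\tau$ is an assignment of spins to a subset of $V$ that has positive probability. The other vertices are *free*. The conditional distribution on $Q^V$ is $\mu^\tau$, and $\tau x$ denotes the union of two consistent assignments.

A *step* is a triple $(\tau,u,a)$ such that $u$ is free and $\tau[u\mapsto a]$ is a pinning. When the step is understood, we put $\tau^+=\tau[u\mapsto a]$. The system is *$b$-marginally bounded* if $\mu^\tau_u(a)\ge b$ for every step.

*c) The Markov property.* Under $\mu^\tau$, distinct connected components of the subgraph induced by the free vertices carry independent spins. This holds because the free vertices of a clique lie in one component. In particular, for $r\ge1$, the spins in $B_{r-1}(u)$ and those outside $B_r(u)$ are independent given the spins on $S_r(u)$.

## III. Couplings of Spin Systems

### A. Basic Definitions and Duality

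Let $d$ be the Hamming distance. For distributions $\nu,\nu'$ on $Q^B$, let $W(\nu,\nu')$ be the minimum of $\mathbb E\,d(X,Y)$ over couplings $(X,Y)$ of $\nu$ and $\nu'$. A *potential* is a real function $f$ with $|f(x)-f(y)|\le d(x,y)$ for all $x,y$.

**Theorem III.1 (Kantorovich–Rubinstein duality [11]).** *$W(\nu,\nu')$ is the maximum of $\nu(f)-\nu'(f)$ over all potentials $f$.*

One direction holds for complex functions too. If $f$ is $L$-Lipschitz on the union of the two supports, an optimal coupling gives
$$|\nu(f)-\nu'(f)|\le L\,W(\nu,\nu').\tag{1}$$

Call a potential *split* if it has the form $\sum_vf_v(\sigma_v)$ with $0\le f_v\le1$. The maximum of $\nu(f)-\nu'(f)$ over split potentials is
$$\operatorname{Inf}(\nu,\nu')=\sum_v d_{\rm TV}(\nu_v,\nu'_v).$$

**Definition III.2.** A spin system $\mu$ is

- *$\eta$-spectrally independent in $\ell_\infty$* if $\operatorname{Inf}(\mu^{\tau^+},\mu^\tau)\le\eta$ for every step;
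- *$C$-coupling independent* if $W(\mu^{\tau^+},\mu^\tau)\le C$ for every step.

It is also common to compare $\mu^{\tau[u\mapsto a]}$ with $\mu^{\tau[u\mapsto a']}$. By convexity and the triangle inequality, this changes either constant by a factor of at most two. Omitting $u$ from the count changes it by at most one.

### B. Changing Several Pins

Hard constraints may prevent us from turning one pinning into another by changing one spin at a time. Removing pins avoids this difficulty.

**Lemma III.3.** *Let $x,y$ be pinnings of the same set that differ exactly on $D$. There is a path of pinnings from $x$ to $y$ with $2|D|$ moves, each of which adds or removes one pin in $D$. Hence, if $\mu$ is $C$-coupling independent, then $W(\mu^x,\mu^y)\le2C|D|$.*

*Proof.* Remove the pins of $x$ on $D$, then add those of $y$. Each intermediate assignment is a restriction of $x$ or of $y$, so it is a pinning. The bound follows from the triangle inequality. ∎

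## IV. Dual Potentials under Pinning

In this section, $\mu$ is $\eta$-spectrally independent in $\ell_\infty$, with $\eta\ge1$. We set
$$A=(8\Delta)^{4\eta}.$$

### A. A Recursion for Potentials

Fix $f:Q^V\to\mathbb R$. For $U\subseteq V$, define its *response*
$$\rho_f(U)=\max\big|\mu^{\tau^+}(f)-\mu^\tau(f)\big|.$$
The maximum is over the steps in which the free set of $\tau$ is exactly $U$. We put $\rho_f(\emptyset)=0$.

The next lemma is the only place where the completeness proof uses spectral independence. It turns a bound on split potentials into a recursion for an arbitrary potential.

**Lemma IV.1 (One-Vertex Recursion).** *If $|U|>2\eta$, then*
$$\rho_f(U)\le\Big(1-\frac{2\eta}{|U|}\Big)^{-1}\frac1{|U|}\sum_{v\in U}\rho_f(U\setminus\{v\}).$$

### B. Potentials that Depend on Few Vertices

Iterating Lemma IV.1 replaces the free set by a sparse random subset, at the cost of a constant factor. Such a subset breaks into small components. If $f$ depends only on $B$, then only the components meeting $B$ matter.

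**Lemma IV.2 (Thinning).** *Let $\psi:[1,\infty)\to[1,\infty)$ be nondecreasing and concave. Suppose that $W(\mu^{\tau^+},\mu^\tau)\le\psi(s)$ for every step in which $\tau$ has $s$ free vertices. Then, for every step and every nonempty $B\subseteq V$,*
$$W(\mu_B^{\tau^+},\mu_B^\tau)\le A\,\psi(\log_2|B|+3).$$

The conclusion of this lemma can be used as its hypothesis.

**Proposition IV.3 (Coupling on a Prescribed Set).** *For every step and every nonempty $B\subseteq V$,*
$$W(\mu_B^{\tau^+},\mu_B^\tau)\le A^2\big(\log_2(\log_2|B|+3)+3\big).$$

*Proof.* The hypothesis of Lemma IV.2 holds trivially for $\psi(s)=s$. Taking $B$ to be the free set shows that it also holds for $\psi(s)=A(\log_2s+3)$. Apply the lemma again with this function. ∎

## V. Soundness and Completeness

A bound proved by coupling is always a valid bound on influences.

**Theorem V.1 (Soundness; well known).** *A $C$-coupling independent system is $C$-spectrally independent in $\ell_\infty$.*

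*Proof.* Apply Theorem III.1 to split potentials. ∎

For completeness, we must remove the dependence on $|B|$ from Proposition IV.3. We first show that a coupling on a large ball extends cheaply to the whole graph.

**Lemma V.2 (Localization).** *Let $\mu$ be $C$-coupling independent. For every step $(\tau,u,a)$ and every integer $R\ge1$,*
$$W(\mu^{\tau^+},\mu^\tau)\le\Big(1+\frac{2C}R\Big)\,W\big(\mu^{\tau^+}_{B_R(u)},\mu^\tau_{B_R(u)}\big).$$

Every finite system is $|V|$-coupling independent. We may therefore apply this lemma with the best constant of the system, before we know any useful bound on that constant.

**Theorem V.3 (Completeness).** *Let $\mu$ be a spin system on a graph of maximum degree at most $\Delta$. If $\mu$ is $\eta$-spectrally independent in $\ell_\infty$, with $\eta\ge1$, then it is $(8\Delta)^{12\eta}$-coupling independent.*

*Proof.* Let $C$ be the maximum of $W(\mu^{\tau^+},\mu^\tau)$ over all steps. Suppose that $C>A^3=(8\Delta)^{12\eta}$, and put $R=\lceil2C\rceil$. Every ball $B$ of radius $R$ satisfies
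$$\log_2|B|+3\le(2C+2)\log_2\Delta+3\le C^2.$$
Apply Lemma V.2 and Proposition IV.3 to a maximizing step. This gives
$$C\le2A^2(2\log_2C+3)<C^{2/3}(4\log_2C+6).$$
Thus $y=C^{1/3}$ satisfies $y<12\log_2y+6$. This is impossible, since $y>A\ge2^{16}$. ∎

Both logarithms in Proposition IV.3 are needed here. The ball can have size exponential in $C$, so a single logarithm would only bound $C$ by a multiple of itself.

## VI. Applications

### A. Decay of Correlations

For an integer $R\ge0$, let $T(R)$ be the maximum, over all steps $(\tau,u,a)$, of
$$W(\mu_F^{\tau^+},\mu_F^\tau),\qquad F=\{v:\operatorname{dist}(u,v)\ge R\}.$$
This measures the effect of one pin on all distant vertices.

*Strong spatial mixing* concerns the opposite direction, the effect of many distant pins on one vertex. It asks that $d_{\rm TV}(\mu_u^{\tau_1},\mu_u^{\tau_2})$ decay exponentially in the distance from $u$ to the set where $\tau_1$ and $\tau_2$ differ.

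**Proposition VI.1 (Spatial Mixing).** *Let $\mu$ be $C$-coupling independent, with $C\ge1$.*

1. *For every $R\ge0$, $\;T(R)\le2C\cdot2^{-R/\lceil4C\rceil}$.*
2. *Suppose also that $\mu$ is $b$-marginally bounded. Let $\tau_1,\tau_2$ be pinnings of the same set that leave $u$ free and agree at all distances less than $R\ge1$ from $u$. Then*
$$d_{\rm TV}(\mu_u^{\tau_1},\mu_u^{\tau_2})\le b^{-1}(1+R\ln\Delta)\,T(R).$$

The second bound loses only the logarithm of the size of a sphere. It therefore needs no assumption on the growth of the graph.

### B. Zeros of the Partition Function

Say that $\mu$ is *$\varepsilon$-zero-free* if $\mu^\tau(e^H)\ne0$ for every pinning $\tau$ and every complex function
$$H(\sigma)=\sum_Kh_K(\sigma_K)\qquad\text{with}\qquad\max_v\sum_{K\ni v}\|h_K\|_\infty\le\varepsilon.$$
Equivalently, the pinned partition functions stay nonzero when each $\varphi_K$ is replaced by $\varphi_Ke^{h_K}$.

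**Proposition VI.2.** *If $\mu$ is $C$-coupling independent, with $C\ge1$, then it is $\varepsilon$-zero-free for $\varepsilon=\frac1{64}\Delta^{-2\lceil16C\rceil-2}$.*

The next statement is a version of results in [9], [10]. We include a proof so that the definitions match.

**Proposition VI.3.** *Let $\mu$ be $b$-marginally bounded and $\varepsilon$-zero-free, with $0<\varepsilon\le1$. Then $\mu$ is $\eta$-spectrally independent in $\ell_\infty$ for*
$$\eta=1+\frac2\varepsilon\ln\frac2{b\varepsilon}.$$
*It suffices to assume zero-freeness for perturbations of the single-vertex factors.*

**Theorem VI.4 (Equivalence).** *Fix $\Delta$ and $b>0$. For a family of $b$-marginally bounded spin systems of maximum degree at most $\Delta$, the following are equivalent, with constants uniform over the family:*

1. *spectral independence in $\ell_\infty$;*
2. *coupling independence;*
3. *exponential decay of $T(R)$, for $R\ge0$;*
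4. *$\varepsilon$-zero-freeness for some $\varepsilon>0$.*

*Each of them implies strong spatial mixing.*

*Proof.* Theorems V.1 and V.3 give $1\Leftrightarrow2$. Proposition VI.1 gives $2\Rightarrow3$ and strong spatial mixing. Taking $R=0$ gives $3\Rightarrow2$. Propositions VI.2 and VI.3 give $2\Rightarrow4\Rightarrow1$. ∎

As an example, consider uniform proper $q$-colourings. By [7], [8], there is an absolute constant $\varepsilon_0>0$ with the following property. For fixed $\Delta\ge3$ and $q\ge(11/6-\varepsilon_0)\Delta$, the total influence of a vertex is bounded uniformly over all graphs of maximum degree $\Delta$ and all pinnings. Greedy recolouring of a closed neighbourhood shows that one can take $b=q^{-\Delta-1}$. Hence strong spatial mixing holds in this range on all graphs, with no girth assumption. For this example, one could also start from the coupling independence established in [6].

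### C. Deterministic Counting

**Theorem VI.5.** *Fix $\Delta,q,b,\eta$. Consider a family of $b$-marginally bounded spin systems with rational factors and maximum degree at most $\Delta$, all $\eta$-spectrally independent in $\ell_\infty$. Suppose that one can test in polynomial time whether a partial assignment is a pinning. Then a deterministic algorithm computes $Z$ within a factor $e^{\pm\varepsilon}$, in time polynomial in the input size and $1/\varepsilon$.*

The test is immediate for positive factors, for independent sets, and for colourings with $q>\Delta$. By Proposition VI.3, the theorem also applies to families that are zero-free merely in a fixed neighbourhood of their own parameters. Unlike polynomial interpolation [19], it needs no zero-free path to an easy instance.

## VII. Limits of Completeness

For a pinning $\tau$, define the influence matrix on the free vertices by
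$$\Psi^\tau(u,v)=\max_{a,a'}d_{\rm TV}\big(\mu_v^{\tau[u\mapsto a]},\mu_v^{\tau[u\mapsto a']}\big).$$
The eigenvalue form of spectral independence [4] bounds the spectral radius of $\Psi^\tau$. This is not enough for Theorem VI.4, as a standard example shows.

**Proposition VII.1.** *There is a family of Ising models of maximum degree $5$, with uniformly bounded marginals, in which every $\Psi^\tau$ has spectral radius at most $9$. The family has none of the four properties in Theorem VI.4, and it does not have strong spatial mixing.*

The degree bound is also necessary. Without it, split potentials can miss almost all of the transport cost.

**Proposition VII.2.** *For every $C$, there is a spin system on a complete graph that is $10$-spectrally independent in $\ell_\infty$ but is not $C$-coupling independent.*

The construction places parity interactions at many scales. One Lipschitz potential detects all the scales together. Under any pinning, split potentials detect only a bounded number of them on average.

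## VIII. Related Work and Discussion

### A. Duality and Coupling

The plan of proving completeness through duality and split assertions comes from [1]. No theorem about quantum programs is used here. In [1], duality reduces the problem directly to split assertions. In our setting it leaves arbitrary Lipschitz potentials, and Sections IV and V supply the remaining reduction. Lipschitz test functions were used in [7], [8] in the other direction, to derive spectral independence from couplings of Markov chains.

### B. Spectral and Coupling Independence

The product of factors arising from Lemma IV.1 resembles the local-to-global bounds of Alev and Lau [13] and of Anari, Liu and Oveis Gharan [2]. Stopping such a recursion at a sparse random set, whose components are small, is an idea of Chen, Liu and Vigoda [3]. Those works apply it to variance or entropy.

The closest earlier work is that of Chen, Feng, Guo, Zhang and Zou [6]. They derive decay of total influence and deterministic counting from coupling independence. Our choice of a sphere with few disagreements follows their argument, and a related recursion over spheres appears in [14]. Proposition VI.1(1) and the counting algorithm are versions of their results, proved here for general hard constraints.

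The implications that start from coupling independence are short, and we claim no priority for them separately. The new implication is Theorem V.3, of which we know no earlier proof. It makes all of them available from a bound on influences alone.

### C. Zeros and Spatial Mixing

Dobrushin and Shlosman [15] proved that mixing and analyticity conditions are equivalent on $\mathbb Z^d$. Theorem VI.4 is an analogue for arbitrary graphs of bounded degree. Gamarnik [16] derived correlation decay from zero-freeness on amenable graphs. Regts [17] treated bounded-degree graphs for several models, using a zero-free region that reaches a trivial parameter value. Liu, Wang, Yin and Yu [18] obtain zero-freeness from complex extensions of Markov chains.

We have not determined the best dependence on $\Delta$ and $\eta$ in Theorem V.3. Also, Proposition VII.1 does not rule out deterministic counting under the eigenvalue form by other methods.

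## IX. Conclusion

On graphs of bounded degree, a uniform bound on total influence always has a coupling proof, with a constant that depends only on that bound and on the degree. With bounded marginals, influence bounds, coupling independence and zero-freeness therefore describe the same families of spin systems.

## Appendix A. Deferred Proofs in "Dual Potentials under Pinning"

**Proof of Lemma IV.1.** Choose a step $(\tau,u,a)$ that attains $\rho_f(U)$, and let $v\in U$. Conditioning on the spin at $v$ gives
$$
\begin{aligned}
\mu^{\tau^+}(f)-\mu^\tau(f)
={}&\sum_c\mu_v^{\tau^+}(c)\Big(\mu^{\tau^+[v\mapsto c]}(f)-\mu^{\tau[v\mapsto c]}(f)\Big)\\
&+\sum_c\big(\mu_v^{\tau^+}(c)-\mu_v^\tau(c)\big)\Big(\mu^{\tau[v\mapsto c]}(f)-\mu^\tau(f)\Big).
\end{aligned}
$$
The first sum is over the support of $\mu_v^{\tau^+}$. The second is over the support of $\mu^\tau_v$, which contains it. All the conditional distributions are therefore defined.

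If $v\ne u$, each bracket in the first sum comes from a step with free set $U\setminus\{v\}$. If $v=u$, the first sum is zero. The last factor in each term of the second sum comes from a step with free set $U$. Hence
$$\rho_f(U)\le\rho_f(U\setminus\{v\})+2\,d_{\rm TV}(\mu_v^{\tau^+},\mu_v^\tau)\,\rho_f(U).$$
Average over $v\in U$. The total variation distances sum to at most $\eta$, and rearranging proves the lemma. ∎

**Proof of Lemma IV.2.** By Theorem III.1, it suffices to bound $\rho_f(U)$ for every nonempty $U$ and every potential $f$ that depends only on $B$. Put
$$m=|U|,\qquad\theta=\frac1{2e\Delta},\qquad k=\lfloor\theta m\rfloor.$$
If $k+1<4\eta$, then $\rho_f(U)\le m<4\eta/\theta\le A$, and we are done because $\psi\ge1$.

Assume that $k+1\ge4\eta$. Let $U'$ be a uniformly random $k$-element subset of $U$. Iterating Lemma IV.1 gives
$$\rho_f(U)\le\prod_{j=k+1}^m\Big(1-\frac{2\eta}j\Big)^{-1}\,\mathbb E\,\rho_f(U').$$
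Since $(1-x)^{-1}\le e^{2x}$ for $0\le x\le1/2$, the product is at most
$$\exp\Big(\frac{4\eta}{k+1}+4\eta\ln\frac m{k+1}\Big)\le e\,\theta^{-4\eta}\le A.$$

Let $L$ be the largest size of a component of $G[U']$ that meets $B$, with $L=1$ if there is none. We claim that $\rho_f(U')\le\psi(L)$.

Consider a step $(\tau,u,a)$ with free set $U'$, and let $\Gamma$ be the component of $u$. By the Markov property, $\mu^{\tau^+}$ and $\mu^\tau$ are the products of their marginals on $\Gamma$ with one common distribution outside $\Gamma$. If $\Gamma$ misses $B$, the two expectations of $f$ agree. Otherwise they differ by at most $W(\mu_\Gamma^{\tau^+},\mu_\Gamma^\tau)$. Extending $\tau$ to a pinning of $V\setminus\Gamma$ leaves these two marginals unchanged. Their distance is therefore at most $\psi(|\Gamma|)\le\psi(L)$, as claimed.

A vertex lies in at most $(e\Delta)^\ell$ connected sets of size $\ell$ [12]. Each such set is contained in $U'$ with probability at most $(k/m)^\ell\le\theta^\ell$. Thus, for $\ell\ge2$,
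$$\Pr[L\ge\ell]\le\min\{1,\,|B|2^{-\ell}\}.$$
Summing over $\ell$ gives $\mathbb EL\le\log_2|B|+3$. By Jensen's inequality,
$$\rho_f(U)\le A\,\mathbb E\,\psi(L)\le A\,\psi(\log_2|B|+3).\qquad∎$$

## Appendix B. Deferred Proofs in "Soundness and Completeness"

**Proof of Lemma V.2.** Let $(X,Y)$ be an optimal coupling of the marginals on $B_R(u)$, and let $w$ be its cost. The spheres of radii $1,\dots,R$ are disjoint. One of them, say $S=S_r(u)$, therefore satisfies $\mathbb E\,d(X_S,Y_S)\le w/R$.

Keep $X$ and $Y$ on $B_r(u)$. Given these values, sample the remaining spins from an optimal coupling of the marginals of $\mu^{\tau X_S}$ and $\mu^{\tau Y_S}$ outside $B_r(u)$. By the Markov property, the result is a coupling of $\mu^{\tau^+}$ and $\mu^\tau$. Its cost inside $B_r(u)$ is at most $w$. By Lemma III.3, its cost outside is at most $2Cw/R$. ∎

## Appendix C. Deferred Proofs in "Applications"

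**Proof of Proposition VI.1.** (1) Put $r_0=\lceil4C\rceil$. The function $T$ is nonincreasing and at most $C$, which proves the bound for $R\le r_0$.

Let $R>r_0$, fix a step, and let $(X,Y)$ be an optimal coupling of $\mu^{\tau^+}$ and $\mu^\tau$. Some sphere $S=S_r(u)$ with $1\le r\le r_0$ has $\mathbb E\,d(X_S,Y_S)\le1/4$. The set $F$ lies outside $B_r(u)$, at distance at least $R-r_0$ from $S$. The Markov property, convexity of $W$, and the path from Lemma III.3 give
$$
\begin{aligned}
W(\mu_F^{\tau^+},\mu_F^\tau)&\le\mathbb E\,W(\mu_F^{\tau X_S},\mu_F^{\tau Y_S})\\
&\le2\,\mathbb E\,d(X_S,Y_S)\,T(R-r_0)\le\tfrac12T(R-r_0).
\end{aligned}
$$
The claim follows by induction.

(2) Let $\tau$ be the common restriction of $\tau_1$ and $\tau_2$ to $B_{R-1}(u)$, and let $S=S_R(u)$. Each $\mu_u^{\tau_i}$ is a mixture of distributions $\mu_u^{\tau x}$, with $x$ in the support of $\mu_S^\tau$. It therefore suffices to show, for each such $x$, that
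$$d_{\rm TV}(\mu_u^{\tau x},\mu_u^\tau)\le\frac{T(R)}{2b}(1+R\ln\Delta).\tag{2}$$

We add the pins of $x$ one at a time, choosing their order as we go. Let $\pi$ be the current pinning, and let $U\subseteq S$ be the set still to be pinned. For $v\in U$ and $\mu_u^\pi(a)>0$, Bayes' rule gives
$$\mu_u^{\pi[v\mapsto x_v]}(a)-\mu_u^\pi(a)=\frac{\mu_u^\pi(a)}{\mu_v^\pi(x_v)}\Big(\mu_v^{\pi[u\mapsto a]}(x_v)-\mu_v^\pi(x_v)\Big).$$
The denominator is at least $b$. For fixed $a$, the absolute values of the brackets sum over $v\in U$ to at most $T(R)$. Summing over $a$ yields
$$\sum_{v\in U}d_{\rm TV}\big(\mu_u^{\pi[v\mapsto x_v]},\mu_u^\pi\big)\le\frac{T(R)}{2b}.$$
Some next pin thus moves the marginal at $u$ by at most $T(R)/(2b|U|)$. Since $\sum_{j=1}^{|S|}1/j\le1+R\ln\Delta$, we obtain (2). ∎

**Proof of Proposition VI.2.** Set
$$R=\lceil16C\rceil,\qquad N=\Delta^{R+1},\qquad\delta=\frac1{2N},$$
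so that $\varepsilon=1/(64N^2)$. Fix an admissible $H$, and write $Z_t(\tau)=\mu^\tau(e^{tH})$ for $t\in[0,1]$. Consider the property
$$|Z_t(\tau^+)-Z_t(\tau)|\le\delta\,|Z_t(\tau)|\qquad\text{for every step}.\tag{3}$$
It implies that no $Z_t(\tau)$ vanishes. Otherwise $Z_t$ would vanish at a full configuration $\sigma$ extending $\tau$, where its value is $e^{tH(\sigma)}$.

The set of $t$ satisfying (3) is closed and contains $0$. We show that (3) implies the same property with $\delta/2$. There are finitely many steps, so the set is then also open in $[0,1]$ and must contain $1$.

Assume (3), and fix a step. As in the previous proof, there is a sphere $S=S_r(u)$, with $1\le r\le R$, such that
$$W(\mu_S^{\tau^+},\mu_S^\tau)\le C/R\le1/16.$$
Define $f(x)=Z_t(\tau x)/Z_t(\tau)$ whenever $x$ assigns spins to a subset of $S$ and $\tau x$ is a pinning. By (3), $|f|\le(1+\delta)^N\le2$, so adding one pin changes $f$ by at most $2\delta$. By Lemma III.3, $f$ is $4\delta$-Lipschitz on the support of $\mu_S^\tau$. Since $\mu_S^\tau(f)=1$, inequality (1) gives
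$$|\mu_S^{\tau^+}(f)-1|\le\delta/4.$$

Let $H_0$ be the sum of the terms $h_K$ with $K\subseteq B_r(u)$. Every other clique avoids $B_{r-1}(u)$. The Markov property therefore gives
$$\frac{Z_t(\tau^+)}{Z_t(\tau)}=\mu_S^{\tau^+}(f\kappa),\qquad\kappa(x)=\frac{\mu^{\tau^+x}(e^{tH_0})}{\mu^{\tau x}(e^{tH_0})}.$$
With $s=\varepsilon N\le1/8$, we have $|H_0|\le s$. Hence
$$|\kappa-1|\le\frac{2(e^s-1)}{2-e^s}\le4s.$$
Combining the estimates,
$$\Big|\frac{Z_t(\tau^+)}{Z_t(\tau)}-1\Big|\le\frac\delta4+8\varepsilon N=\frac\delta2.\qquad∎$$

**Proof of Proposition VI.3.** Fix a step, and put $p=\mu_u^\tau(a)\ge b$. Choose a split potential $f$ on $V\setminus\{u\}$ such that
$$\mu^{\tau^+}(f)-\mu^\tau(f)=\sum_{v\ne u}d_{\rm TV}(\mu_v^{\tau^+},\mu_v^\tau).$$
The function $g(z)=\mu^{\tau^+}(e^{zf})/\mu^\tau(e^{zf})$ is holomorphic and nonzero for $|z|<\varepsilon$. Also $g(0)=1$, and $g'(0)$ equals the sum above.

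Add the perturbation $w\mathbf 1[\sigma_u=a]$. Zero-freeness gives
$$1+p\,g(z)(e^w-1)\ne0\qquad\text{for }|w|\le\varepsilon.$$
The values of $e^w-1$ cover the disc of radius $\varepsilon/2$ about $0$. Consequently $|g(z)|\le2/(b\varepsilon)$.

The holomorphic logarithm of $g$ that vanishes at $0$ thus has real part at most $M=\ln(2/(b\varepsilon))$. Carathéodory's inequality gives $|g'(0)|\le2M/\varepsilon$. The vertex $u$ contributes at most one more to the total influence. ∎

**Proof of Theorem VI.5.** By Theorem V.3 and Proposition VI.1, we can fix a constant $R\ge1$ such that $T(R)\le1/64$ throughout the family. Put $N=\Delta^R$ and $\delta_0=1/(16N)$. We describe a procedure that takes a step $(\tau,u,a)$ and $\delta>0$, and computes $\ln\mu_u^\tau(a)$ within $\delta$.

Once a sphere of constant radius about $u$ is pinned, the marginal at $u$ can be computed exactly by enumerating the spins inside it. We use this fact in both cases below.

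*Base case: $\delta\ge\delta_0$.* Choose a constant radius at which the bound in Proposition VI.1(2) is at most $b\delta_0/4$. Use the pinning test to extend $\tau$ to the sphere of that radius, and compute the resulting marginal at $u$. The true marginal is a mixture over such extensions. The relative error is therefore at most $\delta_0/4$, which suffices.

*Recursive case: $\delta<\delta_0$.* Let $S=S_R(u)$ and $m=\mu_S^\tau$. List the support of $m$ using the test. For $x,y$ in this support, the path in Lemma III.3 expresses $\ln m(x)-\ln m(y)$ as a signed sum of $2d(x,y)$ logarithms of single-vertex marginals. Recursive calls with accuracy $2\delta$ give an estimate $g(x,y)$ with error at most $4\delta\,d(x,y)$.

Find a function $h$ on the support satisfying
$$|h(x)-h(y)-g(x,y)|\le4\delta\,d(x,y)\qquad\text{for all }x,y.$$
This is a linear program of constant size. It is feasible because $\ln m$ is a solution.

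The error $\xi=h-\ln m$ is $8\delta$-Lipschitz, so its oscillation is at most $8\delta N\le1/2$. For the analysis, add a constant to $h$ so that $\min\xi=0$. Then $e^\xi$ takes values in $[1,2]$ and is $16\delta$-Lipschitz. The procedure returns the logarithm of
$$\widehat p=\frac{\sum_xe^{h(x)}\mu_u^{\tau x}(a)}{\sum_xe^{h(x)}}=\mu_u^\tau(a)\,\frac{\mu_S^{\tau^+}(e^\xi)}{\mu_S^\tau(e^\xi)}.$$
By (1), the last ratio differs from $1$ by at most $16\delta\,T(R)\le\delta/4$. The logarithmic error is at most $\delta/2$, which leaves $\delta/2$ for numerical rounding.

Each call makes at most $2Nq^{2N}$ recursive calls, and the recursion has depth $O(\log(1/\delta))$. The running time is therefore polynomial in the input size and $1/\delta$.

Finally, use the test to find a configuration $\sigma$ of positive probability. Order the vertices as $v_1,\dots,v_n$, and let $\sigma_{<i}$ be the restriction of $\sigma$ to the first $i-1$ of them. Then
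$$Z=\frac{\prod_K\varphi_K(\sigma_K)}{\prod_{i=1}^n\mu_{v_i}^{\sigma_{<i}}(\sigma_{v_i})}.$$
Estimate the logarithm of each factor in the denominator within $\varepsilon/(2n)$. ∎

## Appendix D. Deferred Proofs in "Limits of Completeness"

**Proof of Proposition VII.1.** Take the complete rooted trees in which every internal vertex has four children. On each tree, take the zero-field Ising model with $\tanh\beta=1/3$. Its marginals are bounded below uniformly.

Under a pinning, the model is an Ising model on a forest with external fields. Influences multiply along paths. The influence across an edge with effective field $h$ is
$$\tfrac12\big(\tanh(h+\beta)-\tanh(h-\beta)\big)\le\tanh\beta.$$
Thus $\Psi^\tau(u,v)\le3^{-\operatorname{dist}(u,v)}$.

Give each vertex $v$ the weight $w_v=2^{-\operatorname{depth}(v)}$. At most $4^j$ vertices are reached from $u$ by $i$ edges upwards followed by $j$ edges downwards, and each has weight $2^{i-j}w_u$. Hence
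$$\sum_v\Psi^\tau(u,v)\,w_v\le w_u\sum_{i,j\ge0}(2/3)^{i+j}=9w_u.$$
This bounds the spectral radius by $9$.

With no other pins, fixing the root of a tree of height $n$ has total influence $\frac12\sum_{j=0}^n(4/3)^j$. This is unbounded, so all four properties in Theorem VI.4 fail.

Finally, pin every leaf to $+1$. The field at the root is obtained by iterating $h\mapsto4\operatorname{artanh}(\frac13\tanh h)$ from $+\infty$. This map is increasing and has slope $4/3$ at zero, so the iterates stay bounded away from zero. Pinning every leaf to $-1$ gives the opposite field. Strong spatial mixing therefore fails. ∎

**Proof of Proposition VII.2.** We first construct a function that correlates strongly with a potential but weakly with every split potential. We then turn it into a spin system.

*The function.* Let $m\ge4$, and let $\nu$ be uniform on $\{1,\dots,m\}^{m2^m}$. For $0\le k\le m$, partition the coordinates into consecutive blocks of length $m2^k$. Call these the blocks of level $k$. A block $J$ of level $k$ has weight $w_J=2^{k-m}$, so the weights at each level sum to one. For a block of level $k\ge1$, set
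$$\chi_J(x)=\prod_{v\in J}(-1)^{\mathbf 1[x_v=k]}.$$
Summing over the blocks of levels $1,\dots,m$, define
$$f=\tfrac14\sum_J\chi_J,\qquad h=\sum_Jw_J\big(\chi_J-\nu(\chi_J)\big).$$
Changing one coordinate flips at most two of the $\chi_J$, so $f$ is a potential.

Each factor of $\chi_J$ has mean $\lambda=1-2/m\in[1/2,e^{-2/m}]$. Thus $\operatorname{Var}_\nu\chi_J=1-\lambda^{2|J|}\ge1/2$. Disjoint blocks are independent. If $J$ has level $k$ and $J'\subsetneq J$, then at least half of $J$ lies outside $J'$, so
$$|\operatorname{Cov}_\nu(\chi_J,\chi_{J'})|\le2\lambda^{|J|/2}\le2e^{-2^k}.$$
There are fewer than $2^k$ such blocks $J'$, and $w_J+w_{J'}\le2w_J$. Consequently
$$4\,\nu(hf)\ge\frac m2-4\sum_{k\ge1}2^ke^{-2^k}\ge\frac m2-2.\tag{4}$$

We next show that every pinning $\pi$ of $\nu$ satisfies
$$\frac12\sum_v\nu^\pi\Big(\big|\nu^\pi(h\mid x_v)-\nu^\pi(h)\big|\Big)\le8.\tag{5}$$
Suppose that $J$ has $j$ free coordinates, and put $z_J=j/m$. A factor of $\chi_J$ has mean absolute deviation at most $4/m$. The contribution of $J$ to (5) is therefore at most
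$$w_J\,\frac{2j}m\,\lambda^{j-1}\le4w_Jz_Je^{-2z_J}\le8w_J\big(\Phi(z_J)-\Phi(z_J/2)\big),$$
where $\Phi(z)=1-e^{-z}$.

Let $a_k\in[0,1]$ be the sum of $w_J\Phi(z_J)$ over level $k$. The value $z_J$ is the sum of the values for the two halves of $J$. By concavity, the sum of $w_J\Phi(z_J/2)$ over level $k$ is at least $a_{k-1}$. The left side of (5) is thus at most $8\sum_{k=1}^m(a_k-a_{k-1})\le8$.

*The spin system.* Take an integer $M>\|h\|_\infty$. Let a distinguished vertex $o$ have spin $1$ or $2$ with equal probability. Given this spin, sample $M$ independent strings. Each has law $\nu$ if $\sigma_o=1$, and law $(1+h/M)\nu$ if $\sigma_o=2$. Regard the resulting distribution $\mu$ as a spin system on a complete graph. In what follows, $m$ is fixed, $M\to\infty$, and all error terms are uniform over pinnings.

If a string carries the pinning $\pi$, the ratio of its two conditional densities is
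$$1+\frac{h-\nu^\pi(h)}M+O(M^{-2}).$$
Summing (5) over the strings shows that a step at $o$ has total influence at most $1+8+O(1/M)$.

Now consider a step at a vertex $u$ of one string. The other free marginals of that string are within $O(1/M)$ of uniform, both before and after the step. The law of $\sigma_o$ changes by $O(1/M)$. Given $\sigma_o$, the other strings are unaffected, so by the previous estimate their marginals change by $O(1/M)$ in total. This step therefore has total influence at most $1+O(1/M)$. For large $M$, the system is $10$-spectrally independent in $\ell_\infty$.

Finally, the sum of $f$ over the $M$ strings is a potential. Starting from the empty pinning and fixing $\sigma_o=2$ raises its expectation by $\nu(hf)/2$. By (4) and Theorem III.1, the coupling constant is at least $(m-4)/16$. Since $m$ is arbitrary, the proposition follows. ∎
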